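\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\cum}{cum}
\renewcommand{\epsilon}{\varepsilon}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{defin}[thm]{Definition}

\title{Analyticity of the Pressure under Weak Spatial Mixing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
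We prove that weak spatial mixing implies analyticity of the pressure for every
finite-range Markov random field on $\Z^d$, in every dimension. This confirms a
prediction of Ott, who treated the Ising model. No monotonicity is needed, hard
constraints and general spin spaces are allowed, and a mixing rate $o(r^{1-d})$
is enough. For an exponential rate we also obtain tree decay of all truncated
correlations. Applications include a zero-free region for periodic partition
functions and a linear lower bound on mixing times at any singularity of the
pressure.
\end{abstract}

\maketitle

\section{Introduction}

A phase transition in a lattice model can be recognised by a singularity of the
pressure, or by the sensitivity of the system to distant boundary conditions. A
basic problem is to decide whether a system that forgets its boundary conditions
quickly must have an analytic pressure.

The classical result of this kind is due to Dobrushin and Shlosman~\cite{DS87}.
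They showed that \emph{strong} spatial mixing is equivalent to a zero-free region
for the partition functions which is uniform over volumes and boundary
conditions; see~\cite{MO94,OP90} for versions restricted to regular volumes.
Strong mixing controls correlations all the way up to the boundary. The natural
bulk condition is \emph{weak} spatial mixing, which only asks that
\begin{equation}\label{eq:wsm_intro}
\big\|P^\tau_{V,U}-P^{\tau'}_{V,U}\big\|_{\rm TV}\le C|U|e^{-c\dist(U,V^c)},
\end{equation}
where $P^\tau_{V,U}$ is the marginal on $U$ of the Gibbs distribution in $V$ with
boundary condition $\tau$. For planar models without hard constraints, weak mixing
implies strong mixing on squares~\cite{MOS94,Ott25}, and analyticity follows. For
$d\ge3$ a boundary layer can undergo a phase transition of its own while the bulk
remains well behaved~\cite{MO94,Shl86}, and the classical argument is no longer
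available.

Here we study whether~\eqref{eq:wsm_intro} alone implies analyticity. The closest
earlier work is by Ott, who proved this for the ferromagnetic Ising
model~\cite{Ott20} and extended the analysis to the random-cluster
model~\cite{Ott20b}. His proofs use coupling from the past for a monotone Glauber
dynamics. In~\cite{Ott20} he predicted that the conclusion should hold for most
weakly mixing lattice spin models. To our knowledge this has remained open in the
absence of both monotonicity and strong mixing. We obtain:
\begin{itemize}
\item Analyticity of the pressure for all weakly mixing Markov random fields, at
any rate $o(r^{1-d})$, see Theorem~\ref{thm:analytic}.
\item Tree decay of truncated correlations when the rate is exponential, see
Theorem~\ref{thm:tree}.
\item Analyticity of local expectations and absence of zeros of the periodic
partition functions, see Corollary~\ref{cor:gibbs}.
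\end{itemize}

Our argument bears some resemblance to an idea of Brice\~no, Kosloff and Paviato~\cite{BKP26}. To
prove limit theorems for finitary factors of iid fields, they test an observable
against a resampling of the underlying randomness, bound the effect by the tail of
the coding radius, and sum over distances. Spinka~\cite{Spi20} showed, by
resampling blocks of increasing size, that exponentially weakly mixing fields are
finitary factors with power-law tails. These two results cannot simply be
combined, since even exponential tails do not imply analyticity
(Proposition~\ref{prop:example}). We also use a resampling estimate, but we let the
resampled regions depend on the observables. In a product of local functions, each
group of nearby factors is resampled in its own neighbourhood. This replaces the
group by a constant plus a local remainder, whose size is governed by the tail.
Only the remainders pass to the next scale, and a tail exponent above $d$ makes
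their total size decrease geometrically.

The constants produced in this way form a polymer gas, to which we apply the
theorem of Koteck\'y and Preiss~\cite{KP86}. Extracting constants scale by scale
is a standard device of the renormalisation group~\cite{Bry09}, and multi-scale
cluster expansions have been used for disordered systems in~\cite{BCO05,FI84}. The
point here is that all expectations are taken under the unperturbed measure itself,
so that nothing has to be known about boundary layers.

Section~\ref{sec:results} contains the definitions, statements and applications.
The main theorems are proved in Section~\ref{sec:proofs}.

\section{Results}\label{sec:results}

Let $A$ be a standard Borel space and $d\ge1$. We fix a probability measure $\mu$
on $A^{\Z^d}$ which is invariant under the shifts $(T^ix)_j=x_{i+j}$, and write
$\E$ for its expectation. For $Y\subseteq\Z^d$, let $\F_Y$ be the $\sigma$-algebra
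generated by the coordinates in $Y$. Let $L^\infty(Y)$ be the space of complex
$\F_Y$-measurable elements of $L^\infty(\mu)$, with norm $\|\cdot\|$. A function is
\emph{local} if it is $\F_Y$-measurable for a finite $Y$.

Distances on $\Z^d$ are measured in the supremum norm, and a set is
\emph{connected} if it is connected by steps of length one. We put
$B_r=[-r,r]^d\cap\Z^d$ and $Y^r=Y+B_r$, and call a translate of $B_r$ a box of
radius $r$. The \emph{tree length} $\ell(Y)$ of a finite non-empty set $Y$ is the
least cardinality of a connected set containing it.

\subsection{Setup}

\subsubsection{Interactions}

An \emph{interaction} is a family $v=(v_Y)$, indexed by the finite non-empty
subsets of $\Z^d$, of bounded $\F_Y$-measurable complex functions satisfying
$v_{Y+i}=v_Y\circ T^i$. It has \emph{range $R$} if $v_Y=0$ whenever $\diam Y>R$.
For $a>0$, let $\mathcal B_a$ be the Banach space of interactions with
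\[
\|v\|_a=\sum_{Y\ni\mathbf 0}e^{a\ell(Y)}\sup|v_Y|<\infty.
\]
It contains all interactions of finite range. For finite $\Gamma\subset\Z^d$, we set
\[
H^v_\Gamma=\sum_{Y\subseteq\Gamma}v_Y
\qquad\text{and}\qquad
Z_\Gamma(v)=\E\big[\exp H^v_\Gamma\big].
\]

\subsubsection{Weak Spatial Mixing}

We call $\mu$ a \emph{Markov random field} if there is an integer $R\ge1$ such that
$\E[h\mid\F_{V^c}]\in L^\infty(V^R\setminus V)$ for all finite $V$ and
$h\in L^\infty(V)$. Conditional probabilities are not assumed to be positive. For
finite $U\subseteq V$, let
\[
\alpha(U,V)=\sup\big\{\|\E[h\mid\F_{V^c}]-\E[h]\|:\ h\in L^\infty(U),\ \|h\|\le1\big\}.
\]
This quantity is at most $2$, is non-decreasing in $U$, and is non-increasing in $V$.

\begin{defin}
Let $\delta$ be a non-increasing function. A Markov random field is \emph{weakly
mixing at rate $\delta$} if $\alpha(U,V)\le|U|\,\delta(\dist(U,V^c))$ for all finite
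$U\subseteq V$. It is \emph{exponentially weakly mixing} if one can take
$\delta(r)=Ce^{-cr}$ with $c>0$.
\end{defin}

Since $\alpha(U,V)$ is at most twice the supremum over $\tau,\tau'$ of the left side
of~\eqref{eq:wsm_intro}, that inequality implies exponential weak mixing. For
analyticity we need only the following condition on concentric boxes:
\begin{equation}\label{eq:W}
\limsup_{n\to\infty}\alpha(B_n,B_{Ln})<L^{-d}\quad\text{for some integer }L\ge2.
\tag{W}
\end{equation}

\begin{remark}\label{rem:rate}
Weak mixing at a rate $\delta(r)=o(r^{1-d})$ implies~\eqref{eq:W}. Indeed,
conditioning first on $\F_{B_n^c}$ and using the Markov property gives
\[
\alpha(B_n,B_{2n})\le\alpha(B_{n+R}\setminus B_n,B_{2n})
\le|B_{n+R}\setminus B_n|\,\delta(n-R)\longrightarrow0.
\]
\end{remark}

\subsubsection{Resampling Schemes}

The next definition plays the role that the coding and its radius play
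in~\cite{BKP26}.

\begin{defin}
A \emph{resampling scheme} for $\mu$ is a family of linear maps
$\cR_{Y,r}\colon L^\infty(Y)\to L^\infty(Y^r)$ of norm at most one, indexed by finite
non-empty sets $Y$ and integers $r\ge1$, such that
\begin{equation}\label{eq:product}
\E\Big[\prod_{j=1}^nh_j\Big]=\E\Big[\prod_{j=1}^n\cR_{Y_j,r}h_j\Big]
\end{equation}
whenever $n\ge1$, $h_j\in L^\infty(Y_j)$, and $Y_1^r,\dots,Y_n^r$ are pairwise
disjoint. Its \emph{tail} is
\[
\omega(Y,r)=\sup\big\{\|\cR_{Y,r}h-\E[h]\|:\ h\in L^\infty(Y),\ \|h\|\le1\big\}.
\]
\end{defin}

We consider two conditions on the tail. The first is that, for some $C>0$ and $s>d$,
\begin{equation}\label{eq:P}
\omega(Y,r)\le C(m/r)^s\quad\text{for all $m,r\ge1$ and all $Y$ in a box of radius $m$}.
\tag{P}
\end{equation}
The second is that, for some $C,c>0$,
\begin{equation}\label{eq:E}
\omega(Y,r)\le C|Y|e^{-cr}\quad\text{for all $Y$ and $r$}.\tag{E}
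\end{equation}
Note that~\eqref{eq:E} implies~\eqref{eq:P} with $s=d+1$.
Proposition~\ref{prop:scheme} shows that a Markov random field has a scheme
satisfying~\eqref{eq:P} under~\eqref{eq:W}, and one satisfying~\eqref{eq:E} under
exponential weak mixing.

\subsection{Main Results}

Let $\{\Gamma_n\}$ be any F{\o}lner sequence, so that
$|\Gamma_n\cap(\Gamma_n-j)|/|\Gamma_n|\to1$ for all $j\in\Z^d$. The logarithm of
$Z_\Gamma$ below is the holomorphic branch which vanishes at $v=0$.

\begin{thm}[Analyticity]\label{thm:analytic}
Let $\mu$ be a Markov random field satisfying~\eqref{eq:W} or, more generally, let
$\mu$ have a resampling scheme satisfying~\eqref{eq:P}. For every $a>0$ there is
$\epsilon>0$ such that, on the ball $\{v\in\mathcal B_a:\|v\|_a<\epsilon\}$,
\begin{enumerate}[(i)]
\item $Z_\Gamma(v)\ne0$ for every finite $\Gamma\subset\Z^d$;
\item the limit $p(v)=\lim_{n}|\Gamma_n|^{-1}\log Z_{\Gamma_n}(v)$ exists, does not
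depend on the F{\o}lner sequence, and is a holomorphic function of $v$.
\end{enumerate}
In particular, this holds for every Markov random field which is weakly mixing at a
rate $o(r^{1-d})$.
\end{thm}

For a Gibbs measure, $p(v)$ is the change in pressure caused by adding $v$ to the
interaction, see Subsection~\ref{subsec:app}. The second theorem gives a strong
cluster property in the sense of Duneau, Iagolnitzer and Souillard~\cite{DIS73}. The
truncated correlation, or joint cumulant, of bounded functions $f_1,\dots,f_n$ is
\[
\cum(f_1,\dots,f_n)=\partial_{z_1}\cdots\partial_{z_n}
\log\E\big[e^{z_1f_1+\dots+z_nf_n}\big]\Big|_{z=0}.
\]

\begin{thm}[Tree Decay]\label{thm:tree}
Let $\mu$ be an exponentially weakly mixing Markov random field or, more generally,
let $\mu$ have a resampling scheme satisfying~\eqref{eq:E}. There is $b>0$, and for
every $m\ge0$ there is $C_m>0$, such that for all $n\ge1$, all
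$x_1,\dots,x_n\in\Z^d$ and all $f_j\in L^\infty(x_j+B_m)$ with $\|f_j\|\le1$,
\[
|\cum(f_1,\dots,f_n)|\le C_m^n\Big(\prod_{x\in\Z^d}n_x!\Big)e^{-b\,\ell(\{x_1,\dots,x_n\})},
\qquad n_x=|\{j:x_j=x\}|.
\]
\end{thm}

The absence of zeros also yields the classical rate in the Central Limit Theorem.
Write $\Phi$ for the standard normal distribution function.

\begin{cor}\label{cor:BE}
Let $\mu$ be as in Theorem~\ref{thm:analytic}, and let $f$ be a real, bounded, local
function with $\E[f]=0$. Put $S_\Gamma=\sum_{i\in\Gamma}f\circ T^i$ and
$\sigma_\Gamma^2=\E[S_\Gamma^2]$. For every $c_0>0$ there is $C>0$ such that
\[
\sup_{t\in\R}|\mu(S_\Gamma\le t\sigma_\Gamma)-\Phi(t)|\le C|\Gamma|^{-1/2}
\]
for every finite non-empty $\Gamma$ with $\sigma_\Gamma^2\ge c_0|\Gamma|$.
\end{cor}

For comparison, \cite[Corollary~2.10]{BKP26} gives the rate
$\max\{n^{-d/2+\epsilon},n^{-1}\}$ on cubes of side $n$ under strong mixing. That
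result allows H\"older observables and uses the limiting variance.

The hypotheses of~\cite{BKP26} by themselves do not give analyticity. The
obstruction is of the kind found by Dobrushin and Martirosyan~\cite{DM88} for
perturbations of infinite range.

\begin{prop}\label{prop:example}
For every $d\ge2$ there is a finitary factor of an iid field on $\Z^d$, with four
symbols and a coding radius with exponential tail, for which the conclusion of
Theorem~\ref{thm:analytic} fails.
\end{prop}

\begin{remark}
By Theorem~\ref{thm:analytic}, a Markov random field whose pressure is singular
satisfies $\limsup_n\alpha(B_n,B_{Ln})\ge L^{-d}$ for every integer $L\ge2$. We make
no claim that this threshold, or the rate $o(r^{1-d})$, is optimal.
\end{remark}

\subsection{Applications to Statistical Mechanics}\label{subsec:app}

Fix a probability measure $\lambda$ on $A$. Gibbs measures for a real interaction
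$\psi\in\mathcal B_a$ are taken with respect to $\lambda$, with weights
$\exp(\sum_Y\psi_Y)$. The pressure is
\[
P(\psi)=\lim_{n\to\infty}|B_n|^{-1}\log\int\exp(H^\psi_{B_n})\,d\lambda^{B_n}.
\]
For a complex interaction $\psi$ of finite range, let $Z_N^{\rm per}(\psi)$ be the
integral of $\exp(\sum_Y\psi_Y)$ over $N$-periodic configurations, where $Y$ runs
over representatives of the finite sets modulo $N\Z^d$.

\begin{cor}\label{cor:gibbs}
Let $\varphi$ be a real interaction of range $R\ge1$ with a shift-invariant Gibbs
measure $\mu$ satisfying~\eqref{eq:W}. For every $a>0$ there is $\epsilon>0$ such
that the following hold for $\|v\|_a<\epsilon$.
\begin{enumerate}[(i)]
\item For real $v$, we have $P(\varphi+v)=P(\varphi)+p(v)$. Hence $P$ is analytic at
$\varphi$.
\item For real $v$, the interaction $\varphi+v$ has a unique shift-invariant Gibbs
measure $\mu_v$, and $v\mapsto\int f\,d\mu_v$ is analytic for every bounded local $f$.
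\item For complex $v$ of finite range, $Z_N^{\rm per}(\varphi+v)\ne0$ for all $N>4R$.
\end{enumerate}
\end{cor}

\begin{proof}
By the Gibbs property, the marginal of $\mu$ on $B_n$ has density
\[
\exp\big(H^\varphi_{B_n}+O(n^{d-1})\big)\Big/\int\exp(H^\varphi_{B_n})\,d\lambda^{B_n},
\]
which gives (i).

Shift-invariant Gibbs measures for $\varphi+v$ exist and are tangent to the
pressure~\cite[Chapters~4, 5, 15 and~16]{Geo11}. Explicitly, let $f$ be real, bounded
and $\F_Y$-measurable with $Y$ finite, and let $v^f$ be the interaction whose only
terms are $v^f_{Y+i}=f\circ T^i$. Then every such measure $\nu$ satisfies
\[
P(\varphi+v+tv^f)\ge P(\varphi+v)+t\int f\,d\nu,\qquad t\in\R.
\]
By (i), $\int f\,d\nu$ is the derivative of $p$ at $v$ in the direction $v^f$. This
proves (ii). Part (iii) is proved in Subsection~\ref{subsec:conclusion}.
\end{proof}

For a subshift $X$ over a finite alphabet, let $P_X(\psi)$ be the topological
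pressure. It is defined like $P(\psi)$, with the integral replaced by the sum over
the patterns on $B_n$ that occur in $X$.

\begin{cor}
Let $X$ be a subshift of finite type and $\varphi$ a real interaction of finite
range. Suppose that $\varphi$ has a shift-invariant Gibbs measure $\mu$ on $X$, with
support $X$, which is weakly mixing at a rate $o(r^{1-d})$. Then $P_X$ is analytic at
$\varphi$ on the real interactions of $\mathcal B_a$, for every $a>0$.
\end{cor}

\begin{proof}
Let $R\ge1$ bound the range of $\varphi$ and the diameters of the forbidden patterns.
Fix $\theta\in(0,1)$ and put
\[
m=\lfloor\theta n\rfloor,\qquad V=B_{n+2m}\setminus B_n,\qquad
U=B_{n+m+R}\setminus B_{n+m}.
\]
For large $n$ we have $\alpha(U,V)<1$. Since $\mu$ has support $X$, for any
$x,y\in X$ the conditional laws on $U$ given $x|_{V^c}$ and given $y|_{V^c}$ then
share an atom. Gluing along $U$ produces a point of $X$ that equals $x$ on $B_n$ and
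$y$ outside $B_{n+2m}$. The number of such points is thus between $1$ and
$|A|^{|V|}$. Applying the Gibbs property in $B_{n+2m}$ and integrating over $y$,
\[
\mu\big(\{x':x'|_{B_n}=x|_{B_n}\}\big)
=c_n\exp\big(H^\varphi_{B_n}(x)+O(\theta n^d)\big)
\]
uniformly in $x\in X$, with $c_n$ independent of $x$. Summing over patterns determines
$c_n$ up to the same error. Letting $n\to\infty$ and then $\theta\to0$, we get
$P_X(\varphi+v)=P_X(\varphi)+p(v)$ for small real $v$.
\end{proof}

Next let $A$ be finite and $\lambda$ uniform. Denote by $t_{\rm mix}(N)$ the total
variation mixing time, at level $1/4$, of the heat-bath Glauber dynamics on the torus
of side $N$, with each site updated at rate one.

\begin{cor}
Let $\varphi$ be a real interaction of finite range. If $P$ is not analytic at
$\varphi$ in some $\mathcal B_a$, then $\limsup_Nt_{\rm mix}(N)/N>0$.
\end{cor}

\begin{proof}
Suppose that $t_{\rm mix}(N)=o(N)$, and place $B_{2n+R}$ in the torus of side $5n$.
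Start the torus dynamics from the Gibbs distribution in $B_{2n}$ with boundary
condition $\tau$. This distribution is stationary for the dynamics frozen outside
$B_{2n}$. Under the basic coupling, the two dynamics agree on $B_n$ at time $cn$
unless a chain of successive updates, with steps of length at most $R$, has crossed
$B_{2n}\setminus B_n$. Such a chain has at least $k=\lfloor n/R\rfloor$ steps, so this
has probability at most $|B_n|(|B_R|cn)^k/k!$, which tends to zero for small
$c=c(d,R)>0$. Therefore
\[
\sup_{\tau,\tau'}\big\|P^\tau_{B_{2n},B_n}-P^{\tau'}_{B_{2n},B_n}\big\|_{\rm TV}
\le o(1)+2^{-\lfloor cn/t_{\rm mix}(5n)\rfloor}\longrightarrow0.
\]
Any shift-invariant Gibbs measure then satisfies~\eqref{eq:W}, and
Corollary~\ref{cor:gibbs} applies.
\end{proof}

Theorems~\ref{thm:analytic} and~\ref{thm:tree} both cover the following classes.

\begin{enumerate}
\item \emph{The Dobrushin--Shlosman uniqueness regime.} The constructive uniqueness
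criterion of~\cite{DS85} implies~\eqref{eq:wsm_intro}, see also~\cite{MO94}. It
therefore implies analyticity of the pressure, whether or not the interaction is
completely analytic.

\item \emph{Models with hard constraints.} Strong mixing implies weak mixing, so the
colourings, hard-core models and homomorphism spaces listed
in~\cite[Section~2.3]{BKP26} are included.

\item \emph{Probabilistic cellular automata.} Consider the update
$x\mapsto(F((T^ix)|_{B_R},\xi_i))_{i\in\Z^d}$, with fresh iid variables $\xi_i$ at each
step, and let $Q$ be its Markov operator. Suppose that $\mu$ is $Q$-invariant and that
\[
\|Q^th-\E[h]\|\le C|Y|e^{-ct}\|h\|,\qquad h\in L^\infty(Y).
\]
Put $\cR_{Y,r}=Q^t$ with $t=\lfloor r/R\rfloor$. If the sets $Y_j^r$ are disjoint, the
values on the sets $Y_j$ after $t$ steps use disjoint noise variables. Hence
$Q^t\prod_jh_j=\prod_jQ^th_j$, which gives~\eqref{eq:product}, and~\eqref{eq:E}
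holds. Here $\mu$ need not be Markov or Gibbs. When coupling from the past provides a
finitary coding, $\omega(Y,r)$ is at most $2|Y|$ times the probability that the coding
time exceeds $t$. This is the counterpart of the estimate
in~\cite[Proposition~3.4]{BKP26}.
\end{enumerate}

\section{Proofs}\label{sec:proofs}

\subsection{Resampling a Markov Random Field}

\begin{prop}\label{prop:scheme}
Let $\mu$ be a Markov random field of range $R$. Define
\[
\cR_{Y,r}h=\E\big[h\mid\F_{(Y^{r-R})^c}\big]\quad\text{for }r\ge R,
\qquad \cR_{Y,r}h=h\quad\text{for }r<R.
\]
This is a resampling scheme. It satisfies~\eqref{eq:P} if~\eqref{eq:W} holds, and it
satisfies~\eqref{eq:E} if $\mu$ is exponentially weakly mixing.
\end{prop}

\begin{proof}
The Markov property gives $\cR_{Y,r}h\in L^\infty(Y^r)$. To
obtain~\eqref{eq:product}, replace the factors one at a time. When $h_j$ is treated,
every other factor, whether already replaced or not, is measurable with respect to the
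complement of $Y_j^r$. Hence the expectation does not change. For $r\ge R$ we have
$\omega(Y,r)=\alpha(Y,Y^{r-R})$, and always $\omega\le2$. So exponential weak mixing
gives~\eqref{eq:E}.

If $U\subseteq V$ and $V^R\subseteq W$, then
\begin{equation}\label{eq:submult}
\alpha(U,W)\le\alpha(U,V)\,\alpha(V^R,W).
\end{equation}
Indeed, for $h\in L^\infty(U)$ the function $h'=\E[h\mid\F_{V^c}]-\E[h]$ lies in
$L^\infty(V^R)$, has mean zero and norm at most $\alpha(U,V)\|h\|$, and satisfies
$\E[h'\mid\F_{W^c}]=\E[h\mid\F_{W^c}]-\E[h]$.

Assume~\eqref{eq:W}, and choose $s>d$ and $m_0$ with $\alpha(B_n,B_{Ln})\le L^{-s}$
for all $n\ge m_0$. Given $m\ge1$, let $n_0=\max\{m,m_0\}$ and $n_{j+1}=Ln_j+R$, so
that $n_j\le L^j(n_0+R)$. By~\eqref{eq:submult}, $\alpha(B_m,B_n)\le2L^{-js}$ whenever
$n\ge n_j$. Taking $j$ maximal, and using $\alpha\le2$ if $n<n_0$, we get
\begin{equation}\label{eq:alpha_poly}
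\alpha(B_m,B_n)\le C(m/n)^s,\qquad1\le m\le n.
\end{equation}
If $Y\subseteq x+B_m$ and $r\ge4(m+R)$, then $Y^{r-R}\supseteq x+B_n$ with
$n=r-R-m\ge3r/4$, and~\eqref{eq:alpha_poly} gives the bound in~\eqref{eq:P}. For
smaller $r$, that bound follows from $\omega\le2$ after increasing $C$.
\end{proof}

\subsection{A Multi-Scale Expansion}

In this subsection and the next, the lattice may be $\Z^d$ or a torus
$(\Z/N\Z)^d$ with the quotient distance, and shift invariance is not used. The
definitions of tree length and resampling scheme carry over to the torus, with boxes
understood as balls.

Let $I$ be a countable set. For each $i\in I$, let $Y_i$ be a finite non-empty set of
sites and let $g_i\in L^\infty(Y_i)$. For finite $J\subseteq I$, write
\[
Y_J=\bigcup_{i\in J}Y_i,\qquad
\mathcal Z_J=\E\Big[\prod_{i\in J}(1+g_i)\Big],\qquad
|g|_a=\sup_x\sum_{i:\,x\in Y_i}e^{a\ell(Y_i)}\|g_i\|.
\]
Both main theorems will follow from the next statement.

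\begin{prop}\label{prop:main}
Let $a>0$, and let $\mu$ have a resampling scheme satisfying~\eqref{eq:P}. There are
$\epsilon_0>0$ and $b\ge0$ such that, if $|g|_a<\epsilon_0$, then $\mathcal Z_J\ne0$
for all finite $J\subseteq I$, and the numbers
\[
\Psi(S)=\sum_{J\subseteq S}(-1)^{|S\setminus J|}\log\mathcal Z_J,
\qquad S\subseteq I\text{ finite},
\]
satisfy
\begin{equation}\label{eq:Psi}
\sup_x\sum_{S:\,x\in Y_S}|\Psi(S)|\,e^{b\ell(Y_S)}\le1.
\end{equation}
Here the logarithms are defined by continuity along $tg$, $0\le t\le1$.
Under~\eqref{eq:E} one can take $b>0$. The constants $\epsilon_0$ and $b$ depend only
on $d$, $a$ and the constants in the tail condition.
\end{prop}

Since $\Psi(S)$ depends only on $(g_i)_{i\in S}$, it suffices to treat finite $I$,
which we assume until the end of the proof. Fix integers $K\ge4$ and $\rho_0\ge1$, to
be chosen later, and let $\rho_k=K^k\rho_0$.

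We define \emph{trees of level $k$} recursively. Each tree $\tau$ of level $k$ has a
set of leaves $S(\tau)\subseteq I$, a \emph{core} $Y(\tau)=Y_{S(\tau)}$, and a
\emph{remainder} $h_\tau\in L^\infty(Y(\tau)^{\rho_k})$. Two trees of level $k$ are
\emph{linked} if their cores are at distance at most $2\rho_{k+1}$. A set of trees of
level $k\ge1$ is \emph{admissible} if their cores are at mutual distances greater than
$2\rho_k$. Every set of trees of level $0$ is admissible.

\begin{itemize}
\item The trees of level $0$ are the indices $i\in I$, with $S(i)=\{i\}$ and
$h_i=g_i$.
\item A tree $\tau$ of level $k+1$ is a non-empty admissible set of trees of level
$k$, called its children, which is connected under linking. We put
$S(\tau)=\bigcup_{\sigma\in\tau}S(\sigma)$ and
\begin{equation}\label{eq:tree}
F_\tau=\prod_{\sigma\in\tau}h_\sigma,\qquad
w(\tau)=\E[F_\tau],\qquad
h_\tau=\cR_{Y(\tau)^{\rho_k},\,\rho_{k+1}-\rho_k}F_\tau-w(\tau).
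\end{equation}
\end{itemize}
As $F_\tau\in L^\infty(Y(\tau)^{\rho_k})$, the remainder is well defined and lies in
$L^\infty(Y(\tau)^{\rho_{k+1}})$. By~\eqref{eq:product} with one factor,
$\E[h_\tau]=0$ for every tree of positive level. There are finitely many trees of each
level.

Fix $k_*\ge1$ with $2\rho_{k_*}\ge\diam Y_I$. A \emph{polymer} is a tree whose level is
between $1$ and $k_*$. Polymers $\tau,\tau'$ of levels $j,k$ are \emph{compatible} if
\begin{equation}\label{eq:compatible}
\dist(Y(\tau),Y(\tau'))>2\rho_{\min\{j,k\}}.
\end{equation}
Otherwise we write $\tau\nsim\tau'$. The minimum in~\eqref{eq:compatible} is essential:
a polymer of high level excludes polymers of low level only near its core, and not
throughout the region in which it was resampled. For a set $\mathcal L$ of polymers,
let $\Xi(\mathcal L)$ be the sum of $\prod_{\tau\in\mathcal D}w(\tau)$ over all pairwise
compatible subsets $\mathcal D\subseteq\mathcal L$, including the empty one.

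\begin{lem}\label{lem:expansion}
For $J\subseteq I$, let $\mathcal L_J$ be the set of polymers with all leaves in $J$.
Then $\mathcal Z_J=\Xi(\mathcal L_J)$.
\end{lem}

\begin{proof}
All trees in this proof have their leaves in $J$. We claim that, for $0\le k\le k_*$,
\begin{equation}\label{eq:stage}
\mathcal Z_J=\sum_{(\mathcal D,\mathcal A)}\ \prod_{\tau\in\mathcal D}w(\tau)\
\E\Big[\prod_{\sigma\in\mathcal A}h_\sigma\Big].
\end{equation}
For $k=0$, the sum is over $\mathcal D=\varnothing$ and $\mathcal A\subseteq J$. For
$k\ge1$, it is over disjoint sets such that $\mathcal D$ consists of polymers of level
at most $k$, $\mathcal A$ consists of polymers of level $k$, and
$\mathcal D\cup\mathcal A$ is pairwise compatible.

The case $k=0$ is the expansion of $\prod_{i\in J}(1+g_i)$. Assume~\eqref{eq:stage} for
some $k<k_*$. Each set $\mathcal A$ in the sum is admissible, so its connected
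components under linking are trees $\tau_1,\dots,\tau_n$ of level $k+1$. Their cores
are at mutual distances greater than $2\rho_{k+1}$, so they are pairwise compatible.
Conversely, the children of a pairwise compatible set of trees of level $k+1$ form an
admissible set whose components are exactly these trees. The correspondence is
therefore a bijection. Moreover, a polymer of level $j\le k$ is compatible with
$\tau_l$ if and only if it is compatible with all children of $\tau_l$, because the
required separation is $2\rho_j$ in both cases.

The sets $Y(\tau_l)^{\rho_{k+1}}$ are pairwise disjoint, so~\eqref{eq:product}
and~\eqref{eq:tree} give
\[
\E\Big[\prod_{\sigma\in\mathcal A}h_\sigma\Big]
=\E\Big[\prod_{l=1}^nF_{\tau_l}\Big]
=\E\Big[\prod_{l=1}^n\big(w(\tau_l)+h_{\tau_l}\big)\Big].
\]
Expand the last product. Add to $\mathcal D$ the trees for which $w(\tau_l)$ is chosen,
and let the others form the new set $\mathcal A$. Every pair allowed at stage $k+1$
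arises exactly once, which proves the claim.

At stage $k_*$, no two polymers of level $k_*$ are compatible, so $|\mathcal A|\le1$.
Since their remainders have mean zero, only the terms with $\mathcal A=\varnothing$
contribute.
\end{proof}

\subsection{Bounds for the Weights}

We use three elementary geometric facts, for integers $q,r\ge1$.
\begin{enumerate}[(G1)]
\item $|Y|\le\ell(Y)$, $\diam Y\le\ell(Y)$, and
$\ell(Y\cup Y')\le\ell(Y)+\ell(Y')+\dist(Y,Y')$.
\item A box of radius $qr$ is covered by $q^d$ boxes of radius $r$.
\item A set $Y$ is covered by at most $1+2\ell(Y)/r$ boxes of radius $r$.
\end{enumerate}
For (G3), walk around a spanning tree of a smallest connected set containing $Y$, and
centre a box at every $r$-th position.

Set $\kappa=\min\{1,a/3\}$. The tail of the scheme enters only through the next lemma.

\begin{lem}\label{lem:parameters}
Under~\eqref{eq:P}, there are integers $K\ge4$ and $\rho_0\ge1/\kappa$, and a number
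$b\in[0,\kappa]$, such that for all $k\ge0$ and all finite non-empty $Y$,
\begin{equation}\label{eq:contraction}
\omega(Y^{\rho_k},\rho_{k+1}-\rho_k)\,
\exp\Big(-\frac{\ell(Y)}{4\rho_k}+2b\rho_{k+2}\Big)\le\frac1{2eK^d}.
\end{equation}
Under~\eqref{eq:E}, this can be achieved with $b>0$.
\end{lem}

\begin{proof}
Write $t=\ell(Y)/\rho_k$. Under~\eqref{eq:P}, take $b=0$ and
$\rho_0=\lceil1/\kappa\rceil$. The set $Y^{\rho_k}$ lies in a box of radius
$(1+t)\rho_k$, so the left side of~\eqref{eq:contraction} is at most
\[
C(K-1)^{-s}\sup_{t\ge0}(1+t)^se^{-t/4}.
\]
Since $s>d$, any sufficiently large $K$ works.

Under~\eqref{eq:E}, take $K=4$ and $b=\min\{\kappa,c/16\}$. Then
$\rho_{k+1}-\rho_k=3\rho_k$ and $2b\rho_{k+2}\le2c\rho_k$. By (G3),
$|Y^{\rho_k}|\le(1+2t)(4\rho_k+1)^d$. The left side of~\eqref{eq:contraction} is thus
at most
\[
C(4\rho_k+1)^de^{-c\rho_k}\sup_{t\ge0}(1+2t)e^{-t/4},
\]
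and any sufficiently large $\rho_0$ works.
\end{proof}

Fix these parameters and abbreviate $\ell(\tau)=\ell(Y(\tau))$. We measure a tree after
and before its resampling by
\begin{align*}
u(\tau)&=\|h_\tau\|\exp\Big(\kappa|Y(\tau)|+\Big(b+\frac1{\rho_k}\Big)\ell(\tau)
+2b\rho_{k+1}\Big),&&\tau\text{ of level }k,\\
\tilde u(\tau)&=\|F_\tau\|\exp\Big(\kappa|Y(\tau)|+\Big(b+\frac1{2\rho_k}\Big)\ell(\tau)
+2b\rho_{k+1}\Big),&&\tau\text{ of level }k+1.
\end{align*}
Let $\mathcal T_k(x)$ be the set of trees of level $k$ whose core meets $x+B_{\rho_k}$,
and put
\[
\eta_k=\sup_x\sum_{\tau\in\mathcal T_k(x)}u(\tau)\quad(k\ge0),
\qquad
\tilde\eta_k=\sup_x\sum_{\tau\in\mathcal T_k(x)}\tilde u(\tau)\quad(k\ge1).
\]
Since $\kappa+b+1/\rho_0\le a$, we have
\begin{equation}\label{eq:eta0}
\eta_0\le(2\rho_0+1)^de^{2b\rho_1}|g|_a.
\end{equation}

\begin{lem}\label{lem:recursion}
If $e^{K+1}(2K+1)^d\eta_k\le1/4$, then $\tilde\eta_{k+1}\le eK^d\eta_k$ and
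$\eta_{k+1}\le\eta_k/2$.
\end{lem}

\begin{proof}
For a tree $\sigma$ of level $k$, write
$q(\sigma)=u(\sigma)e^{-\ell(\sigma)/(2\rho_k)}$. Let $\tau$ be a tree of level $k+1$
with $n$ children. They are connected under linking, so (G1) gives
\[
\ell(\tau)\le\sum_{\sigma\in\tau}\ell(\sigma)+2(n-1)\rho_{k+1}.
\]
Together with $|Y(\tau)|\le\sum_\sigma|Y(\sigma)|$ and
$\|F_\tau\|\le\prod_\sigma\|h_\sigma\|$, this yields
\begin{equation}\label{eq:merge}
\tilde u(\tau)\le e^{(n-1)K}\prod_{\sigma\in\tau}q(\sigma).
\end{equation}

Let $G_n(\sigma)$ be the sum of
$\prod_{\sigma'\in\mathcal C\setminus\{\sigma\}}e^Kq(\sigma')$ over all sets
$\mathcal C\ni\sigma$ of at most $n$ trees of level $k$, admissible or not, which are
connected under linking. We prove by induction on $n$ that
\begin{equation}\label{eq:G}
G_n(\sigma)\le\exp\Big(1+\frac{\ell(\sigma)}{2\rho_k}\Big).
\end{equation}
Clearly $G_1(\sigma)=1$. Each component of $\mathcal C\setminus\{\sigma\}$ contains a
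tree linked to $\sigma$. Selecting one such tree in each component and using the
induction hypothesis,
\[
G_n(\sigma)\le\prod_{\sigma'\text{ linked to }\sigma}
\big(1+e^Kq(\sigma')G_{n-1}(\sigma')\big)
\le\exp\Big(e^{K+1}\sum_{\sigma'\text{ linked to }\sigma}u(\sigma')\Big).
\]
The core of a tree linked to $\sigma$ meets $Y(\sigma)^{2K\rho_k}$. By (G2) and (G3),
this set is covered by at most $(2K+1)^d(1+2\ell(\sigma)/\rho_k)$ boxes of radius
$\rho_k$. By the assumption on $\eta_k$, the last exponent is at most
$1/4+\ell(\sigma)/(2\rho_k)$, and~\eqref{eq:G} follows.

Every $\tau\in\mathcal T_{k+1}(x)$ has a child $\sigma$ whose core meets
$x+B_{\rho_{k+1}}$. Summing over all such $\sigma$ and using~\eqref{eq:merge},
\eqref{eq:G} and (G2),
\[
\sum_{\tau\in\mathcal T_{k+1}(x)}\tilde u(\tau)
\le\sum_\sigma q(\sigma)\sup_nG_n(\sigma)\le e\sum_\sigma u(\sigma)\le eK^d\eta_k.
\]
This is the first assertion. For the second, \eqref{eq:tree} gives
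\[
\|h_\tau\|\le\omega(Y(\tau)^{\rho_k},\rho_{k+1}-\rho_k)\,\|F_\tau\|
\]
for $\tau$ of level $k+1$. Also $1/\rho_{k+1}-1/(2\rho_k)\le-1/(4\rho_k)$, because
$K\ge4$. Hence~\eqref{eq:contraction} implies $u(\tau)\le\tilde u(\tau)/(2eK^d)$, and
so $\eta_{k+1}\le\eta_k/2$.
\end{proof}

We recall the theorem of Koteck\'y and Preiss. A \emph{cluster} is a non-empty set of
polymers which is connected under incompatibility.

\begin{lem}[\cite{KP86}]\label{lem:KP}
Consider a finite set of polymers with complex weights $w$ and a reflexive, symmetric
incompatibility relation. Suppose that non-negative functions $a_1,a_2$ satisfy
\begin{equation}\label{eq:KP}
\sum_{\tau'\nsim\tau}|w(\tau')|e^{a_1(\tau')+a_2(\tau')}\le a_1(\tau)
\end{equation}
for every polymer $\tau$. Then $\Xi(\mathcal L)\ne0$ for every set $\mathcal L$ of
polymers, and
\[
\log\Xi(\mathcal L)=\sum_{\text{clusters }\mathcal C\subseteq\mathcal L}\phi(\mathcal C),
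\]
where $\phi(\mathcal C)$ depends only on the polymers in $\mathcal C$ and their weights.
The logarithm is the branch which is continuous on the weights
satisfying~\eqref{eq:KP} and vanishes at $w=0$. Moreover, for every polymer $\tau$,
\[
\sum_{\mathcal C\nsim\tau}|\phi(\mathcal C)|
\exp\Big(\sum_{\tau'\in\mathcal C}a_2(\tau')\Big)\le a_1(\tau),
\]
where the sum is over the clusters containing a polymer incompatible with $\tau$.
\end{lem}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
By~\eqref{eq:eta0}, we can choose $\epsilon_0$ so that $|g|_a<\epsilon_0$ implies
\[
e^{K+1}(2K+1)^d\eta_0\le1/4\qquad\text{and}\qquad2^{d+1}eK^d\eta_0\le\kappa.
\]
Lemma~\ref{lem:recursion} and induction give $\eta_k\le2^{-k}\eta_0$ for all $k$, and
then
\[
2^d\sum_{j\ge1}\tilde\eta_j\le2^{d+1}eK^d\eta_0\le\kappa.
\]
For a polymer $\tau$ of level $j$, put
\[
a_1(\tau)=\kappa|Y(\tau)|,\qquad a_2(\tau)=b\big(\ell(\tau)+2\rho_j\big).
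\]
Since $|w(\tau)|\le\|F_\tau\|$, we have
$|w(\tau)|e^{a_1(\tau)+a_2(\tau)}\le\tilde u(\tau)$. If $\tau'$ has level $j$ and
$\tau'\nsim\tau$, then, whatever the level of $\tau$, the core of $\tau'$ meets
$y+B_{2\rho_j}$ for some $y\in Y(\tau)$. By (G2),
\[
\sum_{\tau'\nsim\tau}\tilde u(\tau')\le|Y(\tau)|\,2^d\sum_{j\ge1}\tilde\eta_j\le a_1(\tau).
\]
Thus~\eqref{eq:KP} holds. For each site $x$, we adjoin an auxiliary polymer $\tau_x$ of
level $1$, core $\{x\}$ and weight zero. The same estimate shows that~\eqref{eq:KP}
remains true when any one of these is added.

Lemmas~\ref{lem:expansion} and~\ref{lem:KP} now give $\mathcal Z_J\ne0$. They also apply
to $tg$ for $0\le t\le1$, and the weights depend continuously on $t$, so the two
branches of the logarithm agree. By M\"obius inversion, $\Psi(S)$ is the sum of
$\phi(\mathcal C)$ over the clusters $\mathcal C\subseteq\mathcal L_I$ with
$\bigcup_{\tau\in\mathcal C}S(\tau)=S$.

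Take such a cluster and a rooted spanning tree of its incompatibility graph. The core
of each non-root polymer of level $j$ is within distance $2\rho_j$ of the core of its
parent. By (G1), $b\,\ell(Y_S)\le\sum_{\tau\in\mathcal C}a_2(\tau)$. Finally, if
$x\in Y_S$, then $\mathcal C\nsim\tau_x$. The last bound of Lemma~\ref{lem:KP}, with
$a_1(\tau_x)=\kappa\le1$, gives~\eqref{eq:Psi}.
\end{proof}

\subsection{Analyticity and Tree Decay}\label{subsec:conclusion}

By Proposition~\ref{prop:scheme}, it is enough to work with resampling schemes. Each
$\mathcal Z_J$ is a polynomial in $g$ without zeros on the convex set
$\{|g|_a<\epsilon_0\}$. Hence $\log\mathcal Z_J$ and $\Psi(S)$ are holomorphic there, and
$\log\mathcal Z_J=\sum_{\varnothing\ne S\subseteq J}\Psi(S)$.

\begin{proof}[Proof of Theorem~\ref{thm:analytic}]
Let $I$ be the collection of finite non-empty subsets of $\Z^d$, and let
$g_Y=e^{v_Y}-1$. If $\|v\|_a<\epsilon=\min\{1,\epsilon_0/2\}$, then
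$|g|_a\le2\|v\|_a<\epsilon_0$. We have $Z_\Gamma(v)=\mathcal Z_J$ with
$J=\{Y\in I:Y\subseteq\Gamma\}$, so (i) follows from Proposition~\ref{prop:main}.

Since $\mu$ and $v$ are shift-invariant, so is $\Psi$. Distributing $\Psi(S)$ equally
among the sites of $Y_S$, we obtain
\[
\frac{\log Z_\Gamma(v)}{|\Gamma|}
=\sum_{S:\,\mathbf 0\in Y_S}\frac{\Psi(S)}{|Y_S|}\cdot
\frac{|\{x\in\Gamma:x+Y_S\subseteq\Gamma\}|}{|\Gamma|}.
\]
The last fraction is at most one, and it tends to one along any F{\o}lner sequence.
By~\eqref{eq:Psi} and dominated convergence, the limit exists and equals
\[
p(v)=\sum_{S:\,\mathbf 0\in Y_S}\frac{\Psi(S)}{|Y_S|}.
\]
The functions $|\Gamma_n|^{-1}\log Z_{\Gamma_n}$ are holomorphic and bounded by one. By
Vitali's theorem, $p$ is holomorphic on the intersection of the ball with every complex
line. Being bounded, it is holomorphic on the ball.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
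Apply Proposition~\ref{prop:main} with $a=1$, $b>0$, $I=\{1,\dots,n\}$, $Y_j=x_j+B_m$
and $g_j=e^{z_jf_j}-1$. If $t_0\le1$ and $|z_j|\le t_0/n_{x_j}$ for all $j$, then
$|g|_1\le2t_0|B_m|e^{|B_m|}$. Choose $t_0=t_0(m)>0$ so that this is less than
$\epsilon_0$. For $S\ne I$, the function $\Psi(S)$ does not depend on one of the
variables $z_j$, and so
\[
\cum(f_1,\dots,f_n)=\partial_{z_1}\cdots\partial_{z_n}\Psi(I)\big|_{z=0}.
\]
By~\eqref{eq:Psi}, $|\Psi(I)|\le e^{-b\ell(\{x_1,\dots,x_n\})}$ on the polydisc.
Cauchy's estimate and $k^k\le e^kk!$ give the result with $C_m=e/t_0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:BE}]
Let $f$ be $\F_{B_m}$-measurable. Take $I=\Gamma$, $Y_j=j+B_m$ and
$g_j=e^{zf\circ T^j}-1$. Every set $Y_S$ with $S\ne\varnothing$ meets $\Gamma$, so
by~\eqref{eq:Psi} there is $t_0>0$, independent of $\Gamma$, such that
$|\log\E[e^{zS_\Gamma}]|\le|\Gamma|$ for $|z|\le t_0$. Cauchy's estimates give
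\[
\big|\log\E[e^{itS_\Gamma/\sigma_\Gamma}]+t^2/2\big|\le C|\Gamma|^{-1/2}|t|^3,
\qquad|t|\le t_0\sigma_\Gamma/2.
\]
For $|t|\le c_1|\Gamma|^{1/2}$ with $c_1$ small, the right side is at most $t^2/4$, and
therefore
\[
\big|\E[e^{itS_\Gamma/\sigma_\Gamma}]-e^{-t^2/2}\big|\le C|\Gamma|^{-1/2}|t|^3e^{-t^2/4}.
\]
Esseen's smoothing inequality~\cite[Section~XVI.3]{Fel71} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gibbs}(iii)]
Let $\mu_N$ be the Gibbs distribution of $\varphi$ on the torus of side $N>4R$. The
construction of Proposition~\ref{prop:scheme} gives a resampling scheme for $\mu_N$. We
check that its tail satisfies~\eqref{eq:P} uniformly in $N$.

If $r\ge N+R$, the whole torus is resampled and $\omega(Y,r)=0$. Otherwise, let
$r'=\min\{r,\lfloor N/4\rfloor\}$, so that $r'\ge r/10$. Suppose that $Y$ lies in a box
of radius $m$, which we may centre at the origin. We may assume $r'\ge4(m+R)$, since
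otherwise $\omega\le2$ suffices. Put $n=r'-R-m$. Then $B_n\subseteq Y^{r-R}$, and
$B_{n+R}$ embeds in the torus. The conditional distributions in $B_n$ are the same for
$\mu_N$ and $\mu$, and the marginals of both measures on $B_{n+R}$ are equivalent to
$\lambda^{B_{n+R}}$. So, for $h\in L^\infty(Y)$ with $\|h\|\le1$, the conditional
expectation of $h$ under $\mu_N$ given the complement of $B_n$ is within
$\alpha(B_m,B_n)$ of a constant. By~\eqref{eq:alpha_poly},
\[
\omega(Y,r)\le2\alpha(B_m,B_n)\le C(m/r)^s,
\]
with $C$ independent of $N$.

The ratio $Z_N^{\rm per}(\varphi+v)/Z_N^{\rm per}(\varphi)$ is the expectation under
$\mu_N$ of $\prod_Y(1+g_Y)$, where $g_Y=e^{v_Y}-1$ and $Y$ runs over representatives
modulo $N\Z^d$. Projection to the torus does not increase tree length, so
$|g|_a\le2\|v\|_a$ when $\|v\|_a\le1$. By Proposition~\ref{prop:main}, the ratio is
non-zero for $\|v\|_a$ below a constant independent of $N$.
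\end{proof}

\subsection{A Finitary Factor with Singular Pressure}

\begin{proof}[Proof of Proposition~\ref{prop:example}]
Let $\xi_i$ and $M_i$, $i\in\Z^d$, be independent, with $\xi_i$ uniform on $\{-1,1\}$
and $M_i=n$ with probability $2^{-n}$ for $n\ge1$. Let $\zeta_i$ be the majority of the
signs $\xi_j$ over $j\in i+B_{M_i}$. The field $(\xi_i,\zeta_i)_i$ is a finitary factor
with coding radius $M_{\mathbf 0}$. Suppose that
\[
p(y,z)=\lim_{n\to\infty}|B_n|^{-1}\log\E\Big[\exp\sum_{i\in B_n}(y\xi_i+z\zeta_i)\Big]
\]
exists and is analytic near the origin of $\R^2$. By convexity, the derivatives in $z$
converge. Hence $\partial_zp(y,0)=G(\tanh y)$, where $G(t)$ is the mean of
$\zeta_{\mathbf 0}$ when the $\xi_i$ are iid with mean $t$. So $G$ is analytic at $0$.

Write $|B_n|=2j_n+1$. The derivative of the mean of a majority is the expected number
of pivotal signs, and so
\[
G'(t)=\sum_{n\ge1}2^{-n}(2j_n+1)\binom{2j_n}{j_n}4^{-j_n}(1-t^2)^{j_n}.
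\]
This is a power series in $1-t^2$ with non-negative coefficients. Its radius of
convergence is $1$, because $n/j_n\to0$ for $d\ge2$. By Pringsheim's theorem, it is
singular at the point $1$. However, $G'$ is even and analytic at $0$, so it is an
analytic function of $t^2$ near $0$. This continues the series through the point $1$,
a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCO05}
L.~Bertini, E.~N.~M. Cirillo, and E.~Olivieri.
Graded cluster expansion for lattice systems.
\emph{Comm. Math. Phys.}, 258:405--443, 2005.

\bibitem{BKP26}
R.~Brice\~no, Z.~Kosloff, and N.~Paviato.
Central limit theorems for finitary factors of iid processes.
arXiv:2609.35332, 2026.

\bibitem{Bry09}
D.~C. Brydges.
Lectures on the renormalisation group.
In \emph{Statistical Mechanics}, IAS/Park City Math. Ser. 16. Amer. Math. Soc., 2009.

\bibitem{DM88}
R.~L. Dobrushin and M.~R. Martirosyan.
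Nonfinite perturbations of Gibbs fields.
\emph{Theoret. and Math. Phys.}, 74:10--20, 1988.

\bibitem{DS85}
R.~L. Dobrushin and S.~B. Shlosman.
Constructive criterion for the uniqueness of Gibbs field.
In \emph{Statistical Physics and Dynamical Systems}, pages 347--370. Birkh\"auser, 1985.

\bibitem{DS87}
R.~L. Dobrushin and S.~B. Shlosman.
Completely analytical interactions: constructive description.
\emph{J. Stat. Phys.}, 46:983--1014, 1987.

\bibitem{DIS73}
M.~Duneau, D.~Iagolnitzer, and B.~Souillard.
Decrease properties of truncated correlation functions and analyticity properties for
classical lattices and continuous systems.
\emph{Comm. Math. Phys.}, 31:191--208, 1973.

\bibitem{Fel71}
W.~Feller.
\emph{An Introduction to Probability Theory and Its Applications, Vol.~II}.
Wiley, second edition, 1971.

\bibitem{FI84}
J.~Fr\"ohlich and J.~Z. Imbrie.
Improved perturbation expansion for disordered systems: beating Griffiths singularities.
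\emph{Comm. Math. Phys.}, 96:145--180, 1984.

\bibitem{Geo11}
H.-O. Georgii.
\emph{Gibbs Measures and Phase Transitions}.
De Gruyter, second edition, 2011.

\bibitem{KP86}
R.~Koteck\'y and D.~Preiss.
Cluster expansion for abstract polymer models.
\emph{Comm. Math. Phys.}, 103:491--498, 1986.

\bibitem{MO94}
F.~Martinelli and E.~Olivieri.
Approach to equilibrium of Glauber dynamics in the one phase region. I. The attractive case.
\emph{Comm. Math. Phys.}, 161:447--486, 1994.

\bibitem{MOS94}
F.~Martinelli, E.~Olivieri, and R.~H. Schonmann.
For 2-D lattice spin systems weak mixing implies strong mixing.
\emph{Comm. Math. Phys.}, 165:33--47, 1994.

\bibitem{OP90}
E.~Olivieri and P.~Picco.
Cluster expansion for $d$-dimensional lattice systems and finite-volume factorization
properties.
\emph{J. Stat. Phys.}, 59:221--256, 1990.

\bibitem{Ott20}
S.~Ott.
Weak mixing and analyticity of the pressure in the Ising model.
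\emph{Comm. Math. Phys.}, 377:675--696, 2020. arXiv:1905.12928.

\bibitem{Ott20b}
S.~Ott.
Weak mixing and analyticity in random cluster and low temperature Ising models.
arXiv:2003.05879, 2020.

\bibitem{Ott25}
S.~Ott.
A new perspective on the equivalence between weak and strong spatial mixing in two
dimensions.
arXiv:2502.04117, 2025.

\bibitem{Shl86}
S.~B. Shlosman.
Uniqueness and half-space nonuniqueness of Gibbs states in Czech models.
\emph{Theoret. and Math. Phys.}, 66:284--293, 1986.

\bibitem{Spi20}
Y.~Spinka.
Finitary codings for spatial mixing Markov random fields.
\emph{Ann. Probab.}, 48:1557--1591, 2020.

\end{thebibliography}
\end{document}
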